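\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\mo}{\mathsf{m}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Rotation segments of smooth torus diffeomorphisms]{Almost every segment is the rotation set of a smooth torus diffeomorphism}
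\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact segment contained in a Diophantine line of the plane is the rotation set of a $C^\infty$ diffeomorphism of the two-torus homotopic to the identity. Such segments contain no rational point, so Lebesgue almost every segment gives a smooth counterexample to the Franks--Misiurewicz conjecture. The diffeomorphisms preserve a linear foliation and have no rotational deviations transverse to it. They come from smooth scalar differential equations, quasi-periodic in time and space, with prescribed Diophantine frequencies and prescribed rotation interval. Some arithmetic condition is needed: the segments which are not rotation sets of smooth diffeomorphisms form a residual set, of Hausdorff dimension exactly $3$ in the four-dimensional space of segments.
\end{abstract}

\maketitle

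\section{Introduction and statement of the results}

All orbits of an orientation-preserving circle homeomorphism turn at the same asymptotic speed. If the map is a $C^\infty$ diffeomorphism and this speed is Diophantine, then the map is smoothly conjugate to a rotation~\cite{Yoc84}. On $\T^2=\R^2/\Z^2$, the closest relatives of circle maps are the maps that permute the leaves of a linear foliation as a translation does, since their only freedom is to slide points monotonically along the leaves. When the leaves are circles permuted by an irrational rotation, the asymptotic speed is again unique~\cite{Her83}. We show here that, when the leaves are dense, the speeds can fill any prescribed interval, even though the map is $C^\infty$ and the frequencies are Diophantine.

Let $\tilde f\colon\R^2\to\R^2$ be a lift of a torus homeomorphism $f$ homotopic to the identity. Its asymptotic speeds form the \emph{rotation set} $\rho(\tilde f)$ of Misiurewicz and Ziemian~\cite{MZ89}, which is compact and convex. A basic problem is to decide which convex sets occur. Franks and Misiurewicz~\cite{FM90} conjectured that a segment of positive length can only occur if it has a rational endpoint or contains infinitely many rational points.

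Several parts of this conjecture have been confirmed. Le Calvez and Tal~\cite{LCT18} excluded the segments of irrational slope with a rational point in their interior. For rational slope, the main tool has been the link between bounded rotational deviations and irrational circle factors, developed by J\"ager~\cite{Jag09}, J\"ager and Tal~\cite{JT17}, and Kocsard~\cite{Koc21}. Koropecki, Passeggi and Sambarino~\cite{KPS} proved that a map with such a factor has a single rotation vector. Passeggi and Sambarino~\cite{PS20} then showed that a segment of rational slope without rational points cannot be realized with bounded deviations in the perpendicular direction. Recently, Corr\^ea and Kocsard~\cite{CK26} carried this method to the Dehn twist classes, where bounded vertical deviations from an irrational speed always produce a circle factor.

All of these rigidity theorems concern deviations in a rational direction. For irrational directions, Avila announced in 2014 a minimal $C^\infty$ diffeomorphism whose rotation set is a segment of irrational slope with no rational point. The example is unpublished; see the accounts in~\cite{KPS,LCT18}. It disproves the conjecture, but it does not say how large the failure is. One could still hope that smoothness and a Diophantine condition restore rigidity, as they do on the circle. Locally this is true: a diffeomorphism which is $C^\infty$-close enough to a Diophantine translation, and has an orbit with the same rotation vector, is smoothly conjugate to that translation~\cite{Kar18}. We know of no earlier result realizing a prescribed segment without rational points by a diffeomorphism.

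\subsection{Statements of the main results}

A \emph{segment} will always be compact and of positive length. A vector $\theta\in\R^3$ is \emph{Diophantine} if there are $\gamma>0$ and $\tau\geq1$ such that
\[
|\langle m,\theta\rangle|\geq\gamma|m|^{-\tau}\qquad\text{for every } m\in\Z^3\setminus\{0\}.
\]
A line $\{z\in\R^2:\theta_1z_1+\theta_2z_2+\theta_3=0\}$ is \emph{Diophantine} if $\theta$ is. Such a line has irrational slope and no rational point. Almost every line is Diophantine, and $z_2=\sqrt[3]{2}\,z_1+\sqrt[3]{4}$ is an explicit example.

\begin{maintheorem}\label{thm:A}
Let $I=[\alpha-u,\alpha+u]$ be any segment contained in a Diophantine line. There is $\phi\in C^\infty(\T^2,\R)$ such that
\[
\tilde f(z)=z+\alpha+\phi(z)\,u
\]
is a lift of a $C^\infty$ diffeomorphism $f$ of $\T^2$ homotopic to the identity, and $\rho(\tilde f)=I$.
\end{maintheorem}

\begin{coro}
For Lebesgue almost every $(z,z')\in\R^2\times\R^2$, the segment $[z,z']$ contains no rational point and is the rotation set of a $C^\infty$ diffeomorphism.
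\end{coro}

These diffeomorphisms have no periodic points, and their deviations perpendicular to $I$ vanish identically. By~\cite{KPS}, they have no irrational circle factor. Thus the theorem of Passeggi and Sambarino has no analogue on any Diophantine line, even in class $C^\infty$.

Theorem~\ref{thm:A} follows from a result on differential equations. Given independent vectors $\omega,\omega'\in\R^3$ and $V\in C^\infty(\T^3,\R)$, consider the scalar equations
\begin{equation}\label{eq:ode}
\dot x=V(p+t\omega+x\omega'),\qquad p\in\T^3.
\end{equation}
The asymptotic mean slopes of their solutions form the \emph{rotation interval} (see \S\ref{sec:scalar}). The uniqueness of the rotation number for systems that are quasi-periodic in both time and space is discussed by Aliste-Prieto and J\"ager~\cite[\S4.3]{AJ12}.

\begin{maintheorem}\label{thm:B}
Suppose that the cross product $\omega\times\omega'$ is Diophantine. For every compact interval $J\subset\R$ of positive length, there is $V\in C^\infty(\T^3,\R)$ such that the rotation interval of~\eqref{eq:ode} is $J$.
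\end{maintheorem}

The last result measures the set of segments which cannot be realized. We identify segments with pairs of distinct endpoints, that is, with points of an open subset of $\R^4$.

\begin{maintheorem}\label{thm:C}
The segments which are not the rotation set of any $C^\infty$ diffeomorphism form a residual set of Hausdorff dimension $3$. In fact, a Baire generic segment is not the rotation set of any homeomorphism $f$ such that $f$ and $f^{-1}$ are H\"older continuous.
\end{maintheorem}

In particular, the Diophantine hypothesis in Theorem~\ref{thm:A} cannot be weakened to the rational independence of $\theta_1,\theta_2,\theta_3$. We do not determine the optimal arithmetic condition. Nor do we claim that our examples are minimal, area-preserving or real-analytic.

\subsection{Strategy of the proofs}

After a change of variables, we need an equation with arbitrarily long pieces of solutions of mean slope close to $1$, and others of mean slope close to $-1$. Solutions in the same $(t,x)$-plane cannot cross. We therefore begin with a sparse quasi-periodic \emph{grid} of straight bars of two slopes, and place a switch at every crossing. A \emph{circuit} is an equation whose solutions follow the bars between crossings, together with control parameters at each switch. The controls decide by which bar an incoming solution leaves, and which M\"obius map is applied to the solutions near it.

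The main step, Proposition~\ref{prop:sim}, shows that a circuit can be set to imitate a circuit of exactly the same kind on a much larger grid. The new bars are zigzag routes in the old grid. A new control is obtained by contracting $p$ times by the factor $3$, applying an old control, and expanding $p$ times. This takes a length proportional to $p$ and divides the amplitude of the control by more than $3^p$. Under the Diophantine condition, the scales of consecutive grids are polynomially related. The exponential gain in amplitude then beats every derivative of the cutoff functions, and the equations converge in $C^\infty$. The pieces of bars between crossings survive in the limit and give the two extreme speeds. The sparseness of the grids rules out greater speeds.

Three ingredients have precedents in other settings. Long thin corridors in two directions and at all scales appear in Ziliotto's counterexample to stochastic homogenization~\cite{Zil17}. The sensitivity created by a long contraction followed by a long expansion is central to the work of Young~\cite{You97} and of Wang and You~\cite{WY13} on smooth quasi-periodic cocycles. Hierarchies in which each level simulates the next are used by G\'acs~\cite{Gac01} for cellular automata. No result of these papers is needed below.

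The generic part of Theorem~\ref{thm:C} is a compactness argument based on the theorem of Le Calvez and Tal.

\subsection{Organization of the paper}

Section~\ref{sec:pre} recalls the results we quote, reduces Theorem~\ref{thm:A} to Theorem~\ref{thm:B}, and constructs the grids and the family of M\"obius maps. Section~\ref{sec:AB} builds the circuits and proves Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:C} proves Theorem~\ref{thm:C}.

\section{Preliminaries and notations}\label{sec:pre}

We use the supremum norm $|\cdot|$ on $\R^2$ and $\R^3$. We write $X\lesssim Y$ if $X\leq CY$ with a constant depending at most on the lattice $\Lambda$ introduced below, and $X\asymp Y$ if $X\lesssim Y\lesssim X$.

\subsection{Rotation sets}

The set $\rho(\tilde f)$ consists of all limits of sequences $(\tilde f^{n_j}(z_j)-z_j)/n_j$ with $z_j\in\R^2$ and $n_j\to\infty$. The following results are used only in Section~\ref{sec:C}.

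\begin{theorem}\label{thm:known}
Let $\tilde f$ and $\tilde f_n$ be lifts of torus homeomorphisms homotopic to the identity, with $\tilde f_n\to\tilde f$ uniformly.
\begin{enumerate}[\upshape(i)]
\item Every limit of a sequence of points $z_n\in\rho(\tilde f_n)$ belongs to $\rho(\tilde f)$ \textup{\cite{MZ89}}.
\item If $\rho(\tilde f)$ has nonempty interior, then $\rho(\tilde f_n)\to\rho(\tilde f)$ in the Hausdorff metric \textup{\cite{MZ91}}.
\item The boundary of $\rho(\tilde f)$ contains no segment of irrational slope with a rational point in its relative interior \textup{\cite{LCT18}}.
\end{enumerate}
\end{theorem}

\subsection{Scalar equations}\label{sec:scalar}

Consider the displacements of all solutions of~\eqref{eq:ode} over all time intervals of length $t$. By changing $p$ we may assume that the solution starts at $x(0)=0$. These displacements are thus the values of a continuous function on $\T^3$, and they fill an interval $[m(t),M(t)]$. The function $M$ is subadditive and $m$ is superadditive. The \emph{rotation interval} is
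\[
\Bigl[\,\lim_{t\to\infty}m(t)/t,\ \lim_{t\to\infty}M(t)/t\,\Bigr].
\]

\begin{proposition}\label{prop:reduction}
Theorem~\ref{thm:B} implies Theorem~\ref{thm:A}.
\end{proposition}

\begin{proof}
Put $\omega=(\alpha,1)$ and $\omega'=(u,0)$. Both are orthogonal to the coefficient vector $\theta$ of the line containing $I$, so $\omega\times\omega'$ is Diophantine. Let $V$ be given by Theorem~\ref{thm:B} for $J=[-1,1]$. The time-one map of the vector field $\omega+V\omega'$ on $\T^3$ preserves $\T^2\times\{0\}$. Its restriction is a $C^\infty$ diffeomorphism, with a lift satisfying
\[
\tilde f^n(z)=z+n\alpha+x_z(n)u,
\]
where $x_z$ solves~\eqref{eq:ode} with $p=(z,0)$ and $x_z(0)=0$. This lift commutes with integer translations and has the required form. Every orbit of the flow meets $\T^2\times\{0\}$ once per unit of time, and $V$ is bounded. Hence the interval $\{x_z(n):z\in\R^2\}$ is at bounded Hausdorff distance from $[m(n),M(n)]$, and $\rho(\tilde f)=\alpha+[-1,1]u$.
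\end{proof}

A substitution $x=c_1t+c_2y$ with $c_2>0$ replaces $(\omega,\omega')$ by $(\omega+c_1\omega',c_2\omega')$. It therefore suffices to prove Theorem~\ref{thm:B} for $J=[-1,1]$. Complete $\omega,\omega'$ to a basis of determinant $1$, and let $(t,x,h)$ be the corresponding coordinates. In these coordinates $\Z^3$ becomes a lattice $\Lambda$ of covolume $1$, which is fixed from now on. For $v\in\R^3$ we write
\[
v=(t_v,x_v,h_v),\qquad \bar v=(t_v,x_v),
\]
and call $h_v$ the \emph{height} of $v$. The height is proportional to the scalar product with $\omega\times\omega'$, so
\begin{equation}\label{eq:dioph}
|h_v|\gtrsim|v|^{-\tau}\qquad\text{for every } v\in\Lambda\setminus\{0\}.
\end{equation}
The equations~\eqref{eq:ode} become $\dot x=V(t,x,h)$, where $V$ is $\Lambda$-periodic and $h\in\R$ is a parameter.

\subsection{Lattices}

Let $B\subset\R^3$ be a symmetric convex body. Its $i$-th successive minimum $\lambda_i(B)$ is the least $\lambda$ such that $\lambda B$ contains $i$ independent vectors of $\Lambda$. Let $\Lambda^*$ be the dual lattice. Since the covolume is $1$, the cross product of two vectors of $\Lambda^*$ belongs to $\Lambda$. We use the following standard facts.
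\begin{enumerate}[(L1)]
\item (Minkowski~\cite{Cas59}.) If the interior of $B$ contains no nonzero point of some lattice of covolume $1$, then $\vol B\leq8$. Moreover, $\lambda_1(B)\lambda_2(B)\lambda_3(B)\vol B\asymp1$ for every $B$.
\item (Mahler~\cite[Chapter VIII]{Cas59}.) If the interior of the polar body of $B$ contains no nonzero point of $\Lambda^*$, then $\lambda_3(B)\leq6$. Rounding coordinates with respect to three independent lattice vectors in $6B$, one sees that every translate of $9B$ then meets $\Lambda$.
\item $\#(\Lambda\cap B)\asymp\prod_{i=1}^3\max\{1,1/\lambda_i(B)\}$. For the upper bound, see~\cite{Hen02}. For the lower bound, take independent lattice vectors $v_i\in\lambda_i(B)B$ and the integer combinations $\sum c_iv_i$ with $|c_i|\leq1/(3\lambda_i(B))$.
\end{enumerate}

\subsection{Grids}

Given $b\in(1,2]$ and $T>0$, attach to each $v\in\Lambda$ two \emph{bars} in the $(t,x)$-plane,
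\[
B^\pm(v)=\{\bar v+t(1,\pm b):|t|\leq T\}.
\]
They have \emph{sign} $\pm$ and \emph{height} $h_v$. Bars attached to different lattice points are regarded as different.

\begin{definition}
A tuple $(b,\delta,r,S,T)$ of positive numbers, with $b\in(1,2]$, $\delta\leq1$ and $r\leq T/10$, is a \emph{grid} if the following hold.
\begin{enumerate}[(G1)]
\item For every $P\in\R^2$ and $h\in\R$, there is $v\in\Lambda$ with $|\bar v-P|\leq r$ and $|h_v-h|\leq\delta/4$.
\item Two different bars of the same sign whose heights differ by at most $20\delta$ are at distance at least $S$.
\end{enumerate}
\end{definition}

A \emph{node} is a pair $\nu=(v,v')\in\Lambda^2$ such that $|h_v-h_{v'}|\leq4\delta$ and $B^+(v)$ meets $B^-(v')$. We say that $\nu$ lies on these two bars. Its \emph{position} $P_\nu$ is their intersection point, and its height is $h_\nu=h_v$. Each $v\in\Lambda$ gives a node $[v]=(v,v)$ with position $\bar v$. By (G2), different nodes on the same bar are at distance at least $S$.

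A \emph{wire} is the part of a bar between two consecutive nodes, called its \emph{ends}. It is oriented by increasing $t$, has the sign and height of its bar, and lasts a time at least $S/2$. Nodes and wires are called \emph{elements}. The lattice acts freely on the elements, with finitely many orbits.

For an element $e$ of height $h_e$, put
\[
J_e=[h_e-\delta,h_e+\delta]\ \text{ if $e$ is a wire},\qquad J_e=[h_e-5\delta,h_e+5\delta]\ \text{ if $e$ is a node}.
\]
We say that $e$ is \emph{active} at $h$ if $h\in J_e$. If a wire is active at $h$, then so are its ends. Two elements \emph{interfere} if $\dist(J_e,J_{e'})\leq2\delta$. They are \emph{adjacent} if they are a wire and one of its ends, or two wires with a common end.

Fix smooth cutoffs $\chi_e\colon\R\to[0,1]$, equal to $1$ on $J_e$ and supported within $\delta$ of $J_e$. We take them to be fixed functions of $(h-h_e)/\delta$, one for wires and one for nodes. Then $\|\chi_e\|_{C^k}\leq C_k\delta^{-k}$, and two elements interfere whenever the supports of their cutoffs meet.

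If $Q$ and $Q'$ lie on lines of slopes $b$ and $-b$ which cross at $P$, then
\begin{equation}\label{eq:cross}
|Q-P|\leq2|Q-Q'|\qquad\text{and}\qquad|Q'-P|\leq2|Q-Q'|.
\end{equation}
Together with (G1), this shows that
\begin{equation}\label{eq:midnode}
B^\pm(v)\text{ carries a node within $2r$ of }\bar v+\tfrac T2(1,\pm b).
\end{equation}
In particular, there are wires of both signs.

\begin{lemma}\label{lem:adjacent}
Two different interfering elements at distance less than $S/10$ are adjacent.
\end{lemma}

\begin{proof}
All bars carrying the two elements have heights within $20\delta$ of each other. By (G2), two such bars of the same sign coincide. So the elements are not both nodes. If they are a node and a wire, or two wires of the same sign, then they lie on a common bar. They are then adjacent, since the nodes on that bar are $S$-separated.

There remain two wires $e\subset B^+(v)$ and $e'\subset B^-(v')$. Interference means $|h_v-h_{v'}|\leq4\delta$. Take $Q\in e$ and $Q'\in e'$ with $|Q-Q'|<S/10$, and let $P$ be the crossing point of the two lines. Suppose $P\notin e$. Then $e$ has an end $\nu$ between $Q$ and $P$, and $|P_\nu-Q'|<S$ by~\eqref{eq:cross}. By (G2), the negative bar of $\nu$ is $B^-(v')$. Hence $P=P_\nu\in e$, a contradiction. So $P\in e$, and likewise $P\in e'$. Thus $(v,v')$ is a node, and it is an end of both wires.
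\end{proof}

The next proposition is the only place where~\eqref{eq:dioph} is used.

\begin{proposition}\label{prop:grids}
Let $\kappa=1/(6\tau)$ and $K=2\tau+1$. For every sufficiently large $X$ there is $\delta$ with $X\leq\delta^{-1}\leq X^K$ and the following property. If
\[
r=\delta^{5\kappa-1},\qquad S=\delta^{-\kappa},\qquad T=\delta^{4\kappa-1},
\]
then $(b,\delta,r,S,T)$ is a grid for all $b\in(1,2]$ outside a set of measure less than $\delta^\kappa$.
\end{proposition}

\begin{proof}
\emph{Choice of $\delta$.} Let $w\in\Lambda^*\setminus\{0\}$. Its cross product with a suitable vector of a fixed basis of $\Lambda^*$ is a nonzero vector $v\in\Lambda$ with $|v|\lesssim|w|$ and $|h_v|\lesssim|\bar w|$. So~\eqref{eq:dioph} gives
\begin{equation}\label{eq:dual}
|\bar w|\gtrsim|w|^{-\tau}.
\end{equation}
Among the nonzero $w\in\Lambda^*$ with $|h_w|\leq36X$, let $w_1$ minimize $|\bar w|$, and put $\psi=|\bar w_1|>0$. Among the nonzero $w\in\Lambda^*$ with $|\bar w|<\psi$, let $w_2$ minimize $|h_w|$, and put $H=|h_{w_2}|$. Both vectors exist by (L1), and $H>36X$. The open box $\{|\bar w|<\psi,\ |h_w|<H\}$ contains no nonzero point of $\Lambda^*$, so $\psi^2H\leq1$. By~\eqref{eq:dual} we have $\psi\gtrsim X^{-\tau}$, and hence $H\lesssim X^{2\tau}$. Thus $\delta=36/H$ lies in the stated range.

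The vectors $w_1,w_2$ are not proportional, because $w_2$ has a smaller planar part and a larger height. So $v=w_1\times w_2$ is a nonzero vector of $\Lambda$. It satisfies $|v|\leq2\psi H$ and $|h_v|\leq2\psi^2\leq2/H$. By~\eqref{eq:dioph}, $\psi H\gtrsim H^{1/\tau}$, that is, $1/\psi\lesssim\delta^{6\kappa-1}$. Hence $9/\psi\leq r$ for large $X$.

Fact (L2) applies to the box $B=\{|\bar v|\leq1/\psi,\ |h_v|\leq1/H\}$. It gives $\lambda_3(B)\leq6$, and it gives (G1) because $9/H=\delta/4$.

\emph{A counting estimate.} For $1\leq Y\leq18T$, let $N(Y)$ be the number of nonzero points of $\Lambda$ in $B_Y=\{|\bar v|\leq Y,\ |h_v|\leq20\delta\}$. By~\eqref{eq:dioph}, all these points satisfy
\begin{equation}\label{eq:long}
|\bar v|\gtrsim\delta^{-6\kappa}.
\end{equation}
We claim that
\begin{equation}\label{eq:count}
N(Y)\lesssim Y\delta^{4\kappa}.
\end{equation}
If the points lie on one line through the origin, this follows from~\eqref{eq:long}. Otherwise $\lambda_2(B_Y)\leq1$. Put $M=18T/Y\geq1$. By (L3), $\#(\Lambda\cap MB_Y)\gtrsim M^2N(Y)$. On the other hand, $MB_Y$ contains $6B$, so all its successive minima are at most $1$. By (L1) and (L3),
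\[
\#(\Lambda\cap MB_Y)\asymp\vol(MB_Y)\asymp T^2M\delta.
\]
Therefore $N(Y)\lesssim T^2\delta/M\lesssim YT\delta=Y\delta^{4\kappa}$, as claimed.

\emph{Choice of $b$.} If (G2) fails for $b$, then there is a nonzero $v\in\Lambda$ with
\[
|h_v|\leq20\delta,\qquad|t_v|\leq3T,\qquad\min_\pm|x_v\pm bt_v|\leq3S.
\]
Such a vector has $|\bar v|\leq9T$. By~\eqref{eq:long} it also has $|\bar v|\geq9S$ when $X$ is large, and hence $|t_v|\geq|\bar v|/3$. So it excludes a set of slopes $b$ of measure $\lesssim S/|\bar v|$. Summing over dyadic ranges of $|\bar v|$ and using~\eqref{eq:count}, the total excluded measure is
\[
\lesssim S\delta^{4\kappa}\log(1/\delta)=\delta^{3\kappa}\log(1/\delta).
\]
It is less than $\delta^\kappa$ when $X$ is large.
\end{proof}

\subsection{A word of M\"obius maps}\label{sec:word}

Our controls will only be able to translate solutions. We now show that translations, interleaved with one fixed M\"obius map and its inverse, produce all the other maps we need. Put
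\[
\tr_\sigma(\xi)=\xi+\sigma,\qquad\mo(\xi)=\frac{\xi}{1+\xi/100},
\]
and, for $\sigma\in\R^3$,
\[
\Psi_\sigma=\tr_{\sigma_1}\circ(\mo\circ\tr_{\sigma_2}\circ\mo^{-1})\circ(\mo^{-1}\circ\tr_{\sigma_3}\circ\mo).
\]
The three one-parameter groups in this formula are generated by the vector fields $1$, $(1-\xi/100)^2$ and $(1+\xi/100)^2$, which are linearly independent. So $\sigma\mapsto\Psi_\sigma$ is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of the identity in $\mathrm{PSL}_2(\R)$.

Given $q\geq1$ and a \emph{parameter} $s=(s_0,s_1,\dots,s_{3q})=(s_0,\sigma^1,\dots,\sigma^q)\in[-1,1]^{3q+1}$, let
\[
\Phi_s=\tr_4\circ\Psi_{\sigma^q}\circ\dots\circ\Psi_{\sigma^1}\circ\tr_{s_0}.
\]
We regard this as a word, with \emph{variable letters} $\tr_{s_i}$ and \emph{fixed letters} $\mo$, $\mo^{-1}$, $\tr_4$. A pair $(s,\xi)$ is \emph{admissible} if $\xi$ and $\Phi_s(\xi)$ lie in $[-3,3]$, and all the values obtained by applying the letters to $\xi$ one after another lie in $[-9,9]$. For instance, $(0,-2)$ is admissible and $\Phi_0(-2)=2$.

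An \emph{operation} is an orientation-preserving M\"obius map $g$, together with a compact interval $D\subset[-3,3]$ of positive length such that $g(D)\subset[-3,3]$. A parameter $s$ \emph{performs} it if $s_0=0$, $\Phi_s=g$, and $(s,\xi)$ is admissible for every $\xi\in D$.

\begin{lemma}\label{lem:word}
Each operation is performed by some parameter, for all sufficiently large $q$.
\end{lemma}

\begin{proof}
Let $\xi_1<\xi_2<\xi_3$ be the endpoints and the midpoint of $D$. For $\lambda\in[0,1]$, let $g_\lambda$ be the M\"obius map sending each $\xi_j$ to $(1-\lambda)\xi_j+\lambda(g(\xi_j)-4)$. This is a path in $\mathrm{PSL}_2(\R)$ from the identity to $\tr_{-4}\circ g$, and $g_\lambda(D)\subset[-7,3]$. For large $q$ we can write $g_{j/q}\circ g_{(j-1)/q}^{-1}=\Psi_{\sigma^j}$, with $\max_j|\sigma^j|\to0$ as $q\to\infty$. Since $\mo^{\pm1}([-7,3])\subset(-8,4)$, all intermediate values lie in $[-9,9]$ when $q$ is large.
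\end{proof}

The intervals $c+[-1,1]$, with $c\in\{-2,2\}$, are called \emph{lanes}. For an entry lane $c$ and an exit lane $c'$, we shall use the following operations.
\begin{itemize}
\item \emph{Merge}: $\xi\mapsto c'+\xi/3$, on $[-3,3]$.
\item \emph{Split}: $c+\zeta\mapsto3\zeta$, for $\zeta\in[-1,1]$.
\item \emph{Apply $g$}: $c+\zeta\mapsto c'+g(\zeta)$, for those $\zeta\in[-1,1]$ with $g(\zeta)\in[-1,1]$. Here $g(\zeta)$ is one of $\zeta$, $\zeta/3$, $3\zeta$, or $\mathsf a(9\zeta)/9$ with $\mathsf a\in\{\mo,\mo^{-1},\tr_4\}$.
\end{itemize}
This list is finite and does not depend on $q$. By Lemma~\ref{lem:word}, we may fix once and for all one value of $q$ and a parameter performing each operation in the list.

Take the parameter that applies the identity, and change its coordinate $s_0$ from $0$ to $\sigma\in[-1,1]$. The resulting map is
\begin{equation}\label{eq:gate}
c+\zeta\longmapsto c'+\zeta+\sigma,
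\end{equation}
and the pair is admissible whenever $\zeta$ and $\zeta+\sigma$ lie in $[-1,1]$.

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:AB}

By \S\ref{sec:scalar}, both theorems follow from the next statement.

\begin{theorem}\label{thm:normal}
There is a $\Lambda$-periodic function $V\in C^\infty(\R^3,\R)$ such that the equations $\dot x=V(t,x,h)$ have rotation interval $[-1,1]$.
\end{theorem}

\subsection{Circuits}

Fix a smooth function $\beta(t,x)=\beta_1(t)\beta_2(x)$ as follows. The factor $\beta_1\geq0$ is supported in $(0,1)$ and has integral $1$. The factor $\beta_2$ is supported in $(-20,20)$ and equals $1$ on $[-15,15]$.

For $P\in\R^2$, write $P[\xi]=P+(0,\xi)$. Given an equation $\dot x=W(t,x)$ with $W$ smooth and bounded, write $P\sim Q$ if $P$ and $Q$ lie on the graph of the same solution. This is an equivalence relation.

\begin{definition}
A \emph{circuit} of \emph{size} $R$ and \emph{amplitude} $\epsilon$ on a grid consists of the following data:
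\begin{itemize}
\item a $\Lambda$-periodic function $V\in C^\infty(\R^3,\R)$;
\item for each node $\nu$, two points $\In_\nu,\Out_\nu\in\R^2$, and functions $\beta_{\nu,0},\dots,\beta_{\nu,3q}$ on $\R^2$, each of them a translate of $\epsilon\beta$.
\end{itemize}
Translating $\nu$ by $v\in\Lambda$ must translate its data by $\bar v$. A \emph{controlled field at height $h$} is any function
\begin{equation}\label{eq:controlled}
W(t,x)=V(t,x,h)+\sum_{\nu\text{ active at }h}\ \sum_{i=0}^{3q}s_i(\nu)\beta_{\nu,i}(t,x),
\end{equation}
where the parameters $s(\nu)\in[-1,1]^{3q+1}$ are arbitrary. We require three properties.
\begin{enumerate}[(C1)]
\item The points $\In_\nu,\Out_\nu$ and the supports of the $\beta_{\nu,i}$ lie within $R$ of $P_\nu$. For each $h$, the functions $\beta_{\nu,i}$ in~\eqref{eq:controlled} have pairwise disjoint supports.
\item For every controlled field at any height $h$, and every node $\nu$ active at $h$,
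\[
\In_\nu[\xi]\sim\Out_\nu[\Phi_{s(\nu)}(\xi)]\qquad\text{whenever $(s(\nu),\xi)$ is admissible.}
\]
\item For every controlled field at any height $h$, and every wire of sign $\pm$ from $\nu$ to $\nu'$ which is active at $h$,
\[
\Out_\nu[\pm2+\zeta]\sim\In_{\nu'}[\mp2+\zeta]\qquad\text{for all }\zeta\in[-1,1].
\]
\end{enumerate}
\end{definition}

Thus a positive wire leaves a node by the lane $2$ and enters the next node by the lane $-2$, and a negative wire does the opposite. Note that (C2) holds whatever the parameters of the other nodes are, and (C3) holds for all parameters.

\begin{lemma}\label{lem:base}
There is an absolute constant $R_0\geq2$ such that every grid with $S\geq100R_0$ carries a circuit of size $R_0$ and amplitude $1$.
\end{lemma}

\begin{proof}
Let $\ell$ be the number of letters of the word $\Phi_s$, and put $R_0=\ell+20$. To each element $e$ we attach an open region $O_e\subset\R^2$, lying within $R_0$ of $e$, and a smooth function $V_e$ with compact support in $O_e$. All choices are made equivariantly.

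For a node $\nu$ with $P_\nu=(t_\nu,x_\nu)$, put
\[
\In_\nu=(t_\nu-\ell/2,x_\nu),\qquad\Out_\nu=(t_\nu+\ell/2,x_\nu),\qquad O_\nu=\{|t-t_\nu|<\ell/2,\ |x-x_\nu|<20\}.
\]
Cut $O_\nu$ into $\ell$ time slots of length $1$, one for each letter in the order of application. Each slot contains the support of a translate of $\beta$ centered on $x=x_\nu$. In the slot of the variable letter $\tr_{s_i}$, let $\beta_{\nu,i}$ be this translate and let $V_\nu=0$. In the slot of a fixed letter $\mo^{\pm1}$ or $\tr_4$, let $V_\nu$ be this translate multiplied by $\mp(x-x_\nu)^2/100$ or by $4$, respectively. Across each slot, the flow of $V_\nu+\sum_is_i\beta_{\nu,i}$ applies the corresponding letter to $\xi=x-x_\nu\in[-9,9]$, and keeps $|\xi|\leq15$.

For a positive wire $e$ from $\nu$ to $\nu'$, consider the chord from $\Out_\nu[2]$ to $\In_{\nu'}[-2]$. It has positive slope. Let $y(t)$ be a smooth nondecreasing function, constant near both ends, whose graph joins the same two points and stays within $1$ of the chord. On the open time interval between these points, put
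\[
O_e=\{|x-y(t)|<2\},\qquad V_e(t,x)=\dot y(t)\,\beta_3(x-y(t)),
\]
where $\beta_3$ is smooth, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. The curves $y+\zeta$ with $|\zeta|\leq1$ are solutions of $\dot x=V_e$. Negative wires are treated symmetrically.

Adjacent elements have disjoint regions. Indeed, their time intervals are disjoint, unless they are the two wires entering a node $\nu$ or the two wires leaving it. In these cases the regions lie on opposite sides of $x=x_\nu$. By Lemma~\ref{lem:adjacent}, any two different interfering elements therefore have disjoint regions.

Put $V(t,x,h)=\sum_e\chi_e(h)V_e(t,x)$. If $e$ is active at $h$, then $\chi_e(h)=1$, and no other element contributes on $O_e$ to a controlled field at height $h$. Properties (C1)--(C3) follow.
\end{proof}

\subsection{One circuit simulates the next}

For an integer $p\geq1$, let
\[
L(p)=4+\#\{\text{fixed letters of }\Phi_s\}+(2p+1)(3q+1),
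\]
where letters are counted with multiplicity. This is at most an absolute constant times $p$.

\begin{proposition}\label{prop:sim}
Consider a circuit with function $V$, size $R\leq T$ and amplitude $\epsilon$ on a grid $(b,\delta,r,S,T)$. Let $(b',\delta',r',S',T')$ be another grid with $\eta=b-b'>0$. Let $p\geq1$ and $R'=(L(p)+5)T$, and assume
\begin{equation}\label{eq:hyp}
r\leq\frac{\eta T}{100},\qquad R'\leq\frac{\eta S'}{100},\qquad\delta'\leq\frac{\delta}{100}.
\end{equation}
Then the second grid carries a circuit with function $V'$, size $R'$ and amplitude $3^{-p-2}\epsilon$, such that the following hold.
\begin{enumerate}[\upshape(a)]
\item Every controlled field of the new circuit at height $h$ is a controlled field of the old circuit at height $h$.
\item Such a field equals $V(\cdot,\cdot,h)$ outside the closed $R'$-neighborhoods of the new bars whose heights are within $6\delta'$ of $h$.
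\item $\|V'-V\|_{C^k}\leq C_k\,\epsilon\,(\delta')^{-k}$ for every $k$, where $C_k$ depends only on $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $L=L(p)$, and note that $\eta<1$. A \emph{route} is a finite sequence of old wires, each starting at the node where the previous one ends. Time increases strictly along a route.

\smallskip
\emph{Step 1: routes in the old grid.} Suppose that $v,v'\in\Lambda$ satisfy $|h_v-h_{v'}|\leq\delta$ and $\bar v'-\bar v=(t,x)$, with $0<t\leq T$ and $|x|<bt$. Then $(t,x)=t_+(1,b)+t_-(1,-b)$ with $0<t_\pm<T$. So $(v,v')$ and $(v',v)$ are old nodes, and there are two routes from $[v]$ to $[v']$. The \emph{upper hop} follows $B^+(v)$ and then $B^-(v')$. The \emph{lower hop} follows $B^-(v)$ and then $B^+(v')$. As graphs over $t$, they lie above and below the chord $[\bar v,\bar v']$, respectively. Both have diameter at most $2T$.

Now let $h_*\in\R$, and let $v,v'\in\Lambda$ have heights within $\delta/2$ of $h_*$. Suppose that
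\begin{equation}\label{eq:far}
\bar v'-\bar v=(t,x),\qquad t\geq T,\qquad|x/t|\leq b-\eta/2.
\end{equation}
Divide the chord $[\bar v,\bar v']$ into $m=\lceil2t/T\rceil$ equal parts. Each lasts a time between $T/3$ and $T/2$. By (G1), each interior division point is within $r$ of some $\bar v_j$, where $v_j\in\Lambda$ has height within $\delta/4$ of $h_*$. We obtain a chain $v=v_0,v_1,\dots,v_m=v'$. Each chord $[\bar v_{j-1},\bar v_j]$ lasts a time between $3T/10$ and $T$, and its slope differs from $x/t$ by at most
\begin{equation}\label{eq:slope}
\frac{6r}{3T/10}\leq\frac\eta5.
\end{equation}
Consecutive points of the chain can thus be joined by either hop. Any choice of hops gives a route from $[v]$ to $[v']$, with more than $m$ nodes, lying within $3T$ of $[\bar v,\bar v']$. All its wires and nodes are active at every $h$ with $|h-h_*|\leq\delta/2$.

\smallskip
\emph{Step 2: a route $\Gamma_e$ for each new element $e$.} We make the choices for one element of each $\Lambda$-orbit, nodes first, and extend them by translation.

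For a new node $\mu$, use (G1) to choose $v_\mu,v'_\mu\in\Lambda$, with heights within $\delta/4$ of $h_\mu$, such that
\[
|\bar v_\mu-P_\mu|\leq r,\qquad|\bar v'_\mu-P_\mu-(LT,0)|\leq r.
\]
Step~1, with $h_*=h_\mu$, gives a route $\Gamma_\mu$ from $[v_\mu]$ to $[v'_\mu]$ with at least $L$ nodes.

Let $e$ be a positive new wire from $\mu$ to $\mu'$. Take $v=v'_\mu$, $v'=v_{\mu'}$ and $h_*=h_e$. The heights of $v,v'$ are within $\delta/4+4\delta'\leq\delta/2$ of $h_e$. The points $\bar v,\bar v'$ are within $R'$ of the ends of $e$, and $e$ lasts a time at least $S'/2$. So, by~\eqref{eq:hyp}, the vector $\bar v'-\bar v=(t,x)$ satisfies
\[
t\geq48R'/\eta,\qquad|x/t-b'|\leq6R'/t\leq\eta/8.
\]
Thus~\eqref{eq:far} holds, and $m\geq100$. Let $\Gamma_e$ consist of $\lfloor m/2\rfloor$ upper hops followed by lower hops. It begins and ends with positive old wires. We claim that
\begin{equation}\label{eq:sides}
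x_v<x<x_{v'}\qquad\text{at every point of $\Gamma_e$ other than its endpoints.}
\end{equation}
By~\eqref{eq:slope}, all chords of the chain have slope greater than $1/2$, so each of them rises by at least $3T/20$. The first inequality holds on the upper hops because they lie above their chords. It holds on the lower hops because they start more than $2T$ above $x_v$. The second inequality is proved in the same way.

For a negative new wire, exchange upper and lower hops. Then $\Gamma_e$ begins and ends with negative old wires, and the inequalities in~\eqref{eq:sides} are reversed.

In all cases $\Gamma_e$ lies within $(L+4)T$ of $e$. Its wires and nodes are active at every $h$ in the support of the new cutoff $\chi_e$, since $6\delta'\leq\delta/2$.

\smallskip
\emph{Step 3: disjointness.} We say that a new node \emph{owns} all the old nodes of its route, and that a new wire owns all the old nodes of its route except the first and the last. We claim that two different interfering new elements own no common old node.

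If they are not adjacent, they are at distance at least $S'/10>2R'$ by Lemma~\ref{lem:adjacent}, and their routes are disjoint. It remains to compare a new node $\mu$ and the new wires having $\mu$ as an end. The old nodes owned by the entering wires are earlier than $[v_\mu]$. Those owned by the leaving wires are later than $[v'_\mu]$. Those owned by $\mu$ lie in the closed time interval in between. Finally, by~\eqref{eq:sides}, the two entering wires own nodes on opposite sides of the line $x=x_{v_\mu}$, and the two leaving wires own nodes on opposite sides of the line $x=x_{v'_\mu}$. This proves the claim.

\smallskip
\emph{Step 4: the new circuit.} At each old node of a route, the incoming wire determines an entry lane and the outgoing wire determines an exit lane. To each old node $\nu$ owned by $e$ we assign an operation from \S\ref{sec:word}, with these lanes. We denote by $s^e(\nu)$ the parameter that performs it.

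If $e$ is a wire, every node it owns applies the identity. If $e=\mu$ is a node, the first node of $\Gamma_\mu$ merges and the last one splits. The nodes in between are used in the following order.
\begin{enumerate}[1.]
\item One node applies $\zeta/3$.
\item The letters of $\Phi_s$ are treated in their order of application. For a fixed letter $\mathsf a$, one node applies $\mathsf a(9\zeta)/9$. For the variable letter $\tr_{s_i}$, first $p$ nodes apply $\zeta/3$, then one node $\nu(\mu,i)$ applies the identity, and then $p$ nodes apply $3\zeta$.
\item One node applies $3\zeta$.
\item All remaining nodes apply the identity.
\end{enumerate}
This needs $L$ nodes in total, and $\Gamma_\mu$ has that many. Define
\begin{gather*}
V'(t,x,h)=V(t,x,h)+\sum_{e}\chi_e(h)\sum_{\nu\text{ owned by }e}\ \sum_{i=0}^{3q}s^e_i(\nu)\,\beta_{\nu,i}(t,x),\\
\In'_\mu=\In_{[v_\mu]},\qquad\Out'_\mu=\Out_{[v'_\mu]},\qquad\beta'_{\mu,i}=3^{-p-2}\beta_{\nu(\mu,i),0},
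\end{gather*}
where $e$ runs over the new elements. The sum is locally finite and $\Lambda$-periodic.

\smallskip
\emph{Step 5: verification.} Fix $h$. The new elements $e$ with $h$ in the support of $\chi_e$ interfere with each other. By Steps~2 and~3, they own pairwise disjoint sets of old nodes, all active at $h$. By the old (C1), the terms of the sum defining $V'-V$ therefore have pairwise disjoint supports, which gives (c). The same observation, with $(L+4)T+R\leq R'$, gives the new (C1) and (b).

Consider a new controlled field at height $h$, with parameters $s(\mu)$. It is the old controlled field with the following parameters. An old node $\nu$ owned by some $e$ with $\chi_e(h)\neq0$ has the parameter $\chi_e(h)s^e(\nu)$, with one exception: if $\mu$ is active at $h$, the coordinate $s_0$ of $\nu(\mu,i)$ is $3^{-p-2}s_i(\mu)$ instead of $0$. All other old nodes have parameter $0$. This proves (a).

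Let $e$ be a new wire active at $h$, so that $\chi_e(h)=1$. By the old (C2) and (C3), any $\zeta\in[-1,1]$ is carried unchanged from lane to lane along $\Gamma_e$. The first and last wires of $\Gamma_e$ have the sign of $e$, so the new (C3) holds.

Finally, let $\mu$ be a new node active at $h$, put $s=s(\mu)$, and let $(s,\xi)$ be admissible. Follow the solution through $\In'_\mu[\xi]$ along $\Gamma_\mu$, recording its coordinate $\zeta$ in each lane. After the first two nodes, $\zeta=\xi/9$. Suppose that $\zeta=y/9$ before the nodes of some letter, where $y\in[-9,9]$ is the value to which that letter is applied in the computation of $\Phi_s(\xi)$. For a fixed letter $\mathsf a$, the next value is $\mathsf a(y)/9$. For the letter $\tr_{s_i}$, we obtain from~\eqref{eq:gate}
\[
y/9\ \longmapsto\ 3^{-p-2}y\ \longmapsto\ 3^{-p-2}(y+s_i)\ \longmapsto\ (y+s_i)/9.
\]
Since $(s,\xi)$ is admissible, $\zeta$ stays in $[-1,1]$ throughout, so the old (C2) and (C3) apply at every stage. After the last letter, $\zeta=\Phi_s(\xi)/9$. The next node gives $\Phi_s(\xi)/3\in[-1,1]$, and the split brings the solution to $\Out'_\mu[\Phi_s(\xi)]$. This is the new (C2).
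\end{proof}

\subsection{Convergence}

Apply Proposition~\ref{prop:grids} with a large $X$ to get $\delta_0$, and then repeatedly with $X=\delta_n^{-4/\kappa}$ to get $\delta_{n+1}$. Let $r_n,S_n,T_n$ be the associated numbers. They satisfy
\begin{equation}\label{eq:scales}
\delta_n^{4K/\kappa}\leq\delta_{n+1}\leq\delta_n^4,\qquad S_{n+1}\geq\delta_n^{-4},\qquad r_n=\delta_n^\kappa T_n,\qquad S_n\leq T_n\leq\delta_n^{-1}.
\end{equation}
Put $p_n=\lceil(\log\delta_n)^2\rceil$ and $R_{n+1}=(L(p_{n+1})+5)T_n$. If $\delta_0$ is small enough, then $S_0\geq100R_0$ and, for all $n\geq0$,
\begin{equation}\label{eq:small}
\delta_n^\kappa\leq3^{-n-2}/100,\qquad T_n\leq R_{n+1}\leq\delta_n^{-2}\leq\delta_n^2S_{n+1}.
\end{equation}
In particular, we can choose $b_n\in[1+3^{-n-1},1+2\cdot3^{-n-1}]$ such that $(b_n,\delta_n,r_n,S_n,T_n)$ is a grid. Then $b_n\to1$ and $b_n-b_{n+1}\geq3^{-n-2}$.

By~\eqref{eq:scales} and~\eqref{eq:small}, we have $R_n\leq T_n$, and~\eqref{eq:hyp} holds for the grids $n$ and $n+1$ with $p=p_{n+1}$. Lemma~\ref{lem:base} and Proposition~\ref{prop:sim} thus give a circuit on each grid. The $n$-th circuit has a function $V_n$, size $R_n$ and, for $n\geq1$, amplitude at most $3^{-p_n}$. For $n\geq1$ and every $k$,
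\[
\|V_{n+1}-V_n\|_{C^k}\leq C_k\,3^{-(\log\delta_n)^2}\,\delta_n^{-4Kk/\kappa}.
\]
The right-hand side is summable in $n$. Hence $V_n$ converges in $C^\infty$ to a $\Lambda$-periodic function $V$. Let $A\geq1$ be a common bound for $|V|$ and all the $|V_n|$.

By Proposition~\ref{prop:sim}(a), $V_m(\cdot,\cdot,h)$ is a controlled field of the $n$-th circuit for all $m\geq n$. Letting $m\to\infty$ in (C3) and in Proposition~\ref{prop:sim}(b), we obtain two properties of the limit.
\begin{enumerate}[(P1)]
\item The conclusion of (C3) holds for the equation $\dot x=V(t,x,h)$, for every wire of every grid which is active at $h$.
\item $V(\cdot,\cdot,h)=V_n(\cdot,\cdot,h)$ outside the closed $R_{n+1}$-neighborhoods of the bars of grid $n+1$ whose heights are within $6\delta_{n+1}$ of $h$.
\end{enumerate}

\subsection{The rotation interval}

We first bound the speeds for $V_n$.

\begin{lemma}\label{lem:speed}
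There are numbers $c_n\geq b_n$ with $c_n\to1$ such that every solution of $\dot x=V_n(t,x,h)$ satisfies
\[
|x(t')-x(t)|\leq c_n(t'-t)+AT_n\qquad\text{for all }t\leq t'.
\]
\end{lemma}

\begin{proof}
We omit the index $n$ from $b,\delta,r,R,T$. The function $V_n(\cdot,\cdot,h)$ is the controlled field whose parameters all vanish. Let $v\in\Lambda$ satisfy $|h_v-h|\leq\delta/4$. All wires and nodes on $B^+(v)$ are active at $h$, and $\Phi_0(-2)=2$. By (C2) and (C3), a single solution $y_v$ passes through the points $\Out_\nu[2]$ for all nodes $\nu$ on $B^+(v)$. We apply this to the node $[v]$ and to the node in~\eqref{eq:midnode}. Since $|\dot y_v|\leq A$, whenever $|t-t_v|\leq r$ we get
\[
|y_v(t)-x_v|\leq D,\qquad|y_v(t+T/2)-x_v-bT/2|\leq D,
\]
where $D=C(r+R)$ and $C$ depends only on $A$.

Given a solution $x$ and a time $t$, use (G1) to choose such a $v$ with $\bar v$ within $r$ of $(t,x(t)+D+r)$. Then $x(t)\leq y_v(t)$. Solutions do not cross, so
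\[
x(t+T/2)\leq y_v(t+T/2)\leq x(t)+bT/2+2D+2r.
\]
Choosing $\bar v$ near $(t,x(t)-D-r)$ gives in the same way $x(t+T/2)\geq x(t)+bT/2-2D-2r$. Cutting $[t,t']$ into intervals of length $T/2$ and a remainder proves the inequality with $c_n=b+4(D+r)/T$. By~\eqref{eq:scales} and~\eqref{eq:small}, both $r_n/T_n$ and $R_n/T_n$ tend to $0$, so $c_n\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Take a wire of sign $\pm$ in the $n$-th grid. It has slope $\pm b_n$ and lasts a time at least $S_n/2$. By (P1), some solution of the limit equation passes within $R_n+2$ of both its ends. Since $S_n\to\infty$ and $R_n/S_n\to0$, we obtain arbitrarily long pieces of solutions whose mean slopes tend to $\pm1$. So the rotation interval contains $[-1,1]$.

Conversely, let $x$ be a solution of $\dot x=V(t,x,h)$ on a time interval of length $N_n=S_{n+1}/(2A)$. Its graph has diameter at most $S_{n+1}/2$. Say that $x$ \emph{visits} one of the bars in (P2) at the time $t$ if $(t,x(t))$ is within $R_{n+1}$ of that bar. By (G2), it visits at most one bar of each sign.

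Cut the time interval at the first visit to a bar, and at the last visit to that same bar. If the other bar is visited afterwards, cut again at the first and last of those later visits. This gives at most five pieces. At most three of them contain no visit in their interior. On these, $x$ solves the equation of $V_n$ by (P2), and Lemma~\ref{lem:speed} applies. Each of the remaining pieces, at most two in number, begins and ends within $R_{n+1}$ of one line of slope $\pm b_{n+1}$. The displacement over such a piece is at most $b_{n+1}$ times its duration, plus $6R_{n+1}$. The total displacement is therefore bounded in absolute value by
\[
c_nN_n+3AT_n+12R_{n+1}.
\]
By~\eqref{eq:small}, this is $(1+o(1))N_n$ as $n\to\infty$, uniformly in the solution. So the rotation interval is contained in $[-1,1]$.
\end{proof}

This completes the proof of Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

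Let $\mathcal E$ be the set of segments which are not the rotation set of any $C^\infty$ diffeomorphism. Let $\mathcal D$ be the set of segments of irrational slope with a rational point in their relative interior. The set $\mathcal D$ is dense in the space of segments, and $\mathcal D\subset\mathcal E$ by Theorem~\ref{thm:known}(iii).

\subsection{Category}

For $j\geq1$, let $\mathcal K_j$ be the set of lifts $\tilde f$ of homeomorphisms homotopic to the identity such that $|\tilde f(0)|\leq j$ and
\[
|\tilde f^{\pm1}(z)-\tilde f^{\pm1}(z')|\leq j\,|z-z'|^{1/j}\qquad\text{whenever }|z-z'|\leq1.
\]
By the Arzel\`a--Ascoli theorem, $\mathcal K_j$ is compact for uniform convergence. Every lift of a H\"older homeomorphism with H\"older inverse, homotopic to the identity, belongs to some $\mathcal K_j$. Let $\mathcal S_j$ be the set of segments which are rotation sets of elements of $\mathcal K_j$.

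Suppose that a segment $I\in\mathcal D$ is the limit of segments $\rho(\tilde f_n)$ with $\tilde f_n\in\mathcal K_j$. After passing to a subsequence, $\tilde f_n\to\tilde f\in\mathcal K_j$. By Theorem~\ref{thm:known}(i), $I\subset\rho(\tilde f)$. By Theorem~\ref{thm:known}(ii), $\rho(\tilde f)$ has empty interior, so it equals its boundary. This contradicts Theorem~\ref{thm:known}(iii).

Hence the closure of $\mathcal S_j$ misses the dense set $\mathcal D$, and $\bigcup_j\mathcal S_j$ is meagre. This proves the last assertion of Theorem~\ref{thm:C}, and shows that $\mathcal E$ is residual.

\subsection{Dimension}

The set $\mathcal D$ contains all segments $[z,-\lambda z]$ with $\lambda>0$ and $z$ of irrational slope. These form a subset of full measure in a three-dimensional submanifold, so $\dim_H\mathcal E\geq3$.

By Theorem~\ref{thm:A}, every segment in $\mathcal E$ lies on a line which is not Diophantine. The map sending a segment to its line is a submersion with two-dimensional fibers. It thus suffices to recall why the non-Diophantine points of the projective plane form a set of dimension at most $1$.

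Cover the projective plane by three squares, in each of which one coordinate of $\theta$ equals $1$ and the other two lie in $[-1,1]$. Fix $\tau\geq1$. A non-Diophantine point of a square belongs to infinitely many of the sets $\{|\langle m,\theta\rangle|<|m|^{-\tau}\}$, with $m\in\Z^3\setminus\{0\}$. For large $|m|$, such a set meets the square within a strip of width $O(|m|^{-\tau-1})$. That intersection is covered by $O(|m|^{\tau+1})$ balls of radius $|m|^{-\tau-1}$. The series $\sum_m|m|^{(\tau+1)(1-d)}$ converges for $d>1+3/(\tau+1)$, so the dimension is at most $1+3/(\tau+1)$. Letting $\tau\to\infty$ gives $\dim_H\mathcal E\leq3$, and Theorem~\ref{thm:C} follows.

The same estimate shows that almost every segment lies on a Diophantine line, which gives the corollary of Theorem~\ref{thm:A}.\qed

\end{document}
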